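\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{ques}{Question}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Mcg}{\mathrm{Mod}}
\newcommand{\PMF}{\mathcal{PMF}}
\newcommand{\EL}{\mathcal{EL}}
\newcommand{\UE}{\mathcal{UE}}
\newcommand{\Cob}{\mathcal{COB}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\df}{def}

\begin{document}
\title{N\"obeling spaces of uniquely ergodic foliations in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $S$ be an orientable surface whose sphere of projective measured foliations has dimension $2n+1\geq 3$. For each $k\leq n$, we prove that the uniquely ergodic foliations with at most $k$ independent saddle connections form a space homeomorphic to the $k$--dimensional N\"obeling space. The cobounded ones among them form a $k$--dimensional, $(k-1)$--connected and locally $(k-1)$--connected space. There is no restriction on the genus, and the range of $k$ in the first statement is optimal.
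\end{abstract}
\maketitle

\section{Introduction}
Let $S$ be an orientable surface of genus $g$ with $p$ punctures, and put $n=3g-4+p$. The space $\PMF$ of projective measured foliations on $S$ is a sphere of dimension $2n+1$. It contains the set $\UE$ of \emph{uniquely ergodic} foliations, which are the arational foliations with only one transverse measure up to scale. It also contains the set $\Cob$ of \emph{cobounded} foliations, which are the vertical foliations of Teichm\"uller rays that are bounded in moduli space. The first set has full measure \cite{Masur82,Veech} and contains the second \cite{Masur92}.

Chaika and Hensel \cite{CH1} proved that $\UE$ and $\Cob$ are path-connected and locally path-connected, and stay path-connected when finitely many points are deleted, provided that $g\geq5$, or $g\geq 2$ and $p\geq1$. Their proof builds on work of Leininger and Schleimer \cite{LS}, and in \cite{CH2} they make the paths uniformly thick. More is known about the ending lamination space $\EL$, in which $\UE$ embeds. Gabai showed that $\EL$ is $(n-1)$--connected and locally $(n-1)$--connected \cite{Gabai1,Gabai2}. Hensel and Przytycki conjectured that $\EL$ is the $n$--dimensional N\"obeling space and proved this for $n=1$ \cite{HP}. Gabai proved it for $g=0$ \cite{Gabai2}. Here the \emph{N\"obeling space} $\nu^k$ is the set of points of $\RR^{2k+1}$ with at most $k$ rational coordinates. It is $k$--dimensional, $(k-1)$--connected and locally $(k-1)$--connected, and it contains a copy of every separable metric space of dimension $k$.

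We filter $\UE$ by the number of saddle connections and determine the homeomorphism types of the first $n+1$ terms, on every surface. For an arational foliation $F$, let $s(F)$ be the number of unpunctured complementary regions of its geodesic lamination. Put $\omega(F)=1$ if this lamination is orientable, and $\omega(F)=0$ otherwise. The \emph{defect} of $F$ is
\[ \df(F)=4g-4+p-s(F)-\omega(F). \]
If we represent $F$ with one prong at each puncture and three at every other singularity, then it has $4g-4+p-s(F)$ saddle connections. The defect is the number of independent conditions that these impose (Lemma~\ref{lem:defect}). We write $\UE_k$, $\Cob_k$ and $\EL_k$ for the subsets where the defect is at most $k$. They are invariant under the mapping class group, and each $\UE_k$ has full measure.

\begin{thm}\label{thm:main}
Suppose that $n=3g-4+p\geq1$, and let $0\leq k\leq n$.
\begin{enumerate}
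\item The space $\UE_k$ is homeomorphic to $\nu^k$. So is the complement in $\UE_k$ of any $\sigma$--compact subset of $\UE_k$.
\item The space $\Cob_k$ has dimension $k$. If $\Cob_k\subset X\subset\UE$ and $E$ is finite, then $X\setminus E$ is $(k-1)$--connected and locally $(k-1)$--connected.
\end{enumerate}
\end{thm}

The case $k=1$ of (2) contains the theorem of \cite{CH1} and extends it to all surfaces for which $\PMF$ has dimension more than one. It also shows that defect one is enough to build paths, whereas $\UE_0$ is totally disconnected. The case $k=n$ shows that $\UE$ and $\Cob$ are $(n-1)$--connected. Our proof gives $\EL_k\cong\nu^k$ as well (Theorem~\ref{thm:general}).

The range of $k$ in (1) cannot be enlarged. The space $\nu^k$ contains the van Kampen--Flores complex, which does not embed in $\RR^{2k}$. So for $k>n$ no subset of $\PMF$ is homeomorphic to $\nu^k$.

The theorem does not determine the homeomorphism type of all of $\UE$ in general. The set $\UE_n$ is given by $s+\omega\geq g$, so it equals $\UE$ for punctured spheres. In positive genus it can omit some foliations, which lie in countably many polytopes of dimension at most $n$.

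\subsection*{Strategy of the Proof and Plan of the Paper}
We work in $\EL$ and verify the topological characterisation of $\nu^k$ due to Ageev, Levin and Nag\'orko. The bound $\dim\EL_k\leq k$ follows from a known argument \cite{Gabai2,BB}, and related filtrations appear in \cite{Ham,BBR}. The main task is to move $k$--dimensional families of laminations into $\Cob_k$.

Section~\ref{sec:cells} collects background. Section~\ref{sec:markers} turns maps into $\PMF$ into maps into $\EL$ while keeping prescribed leaves. This is Gabai's method of markers and cascades \cite{Gabai2}. We need it in a particular form, so we give full proofs.

The central step is Section~\ref{sec:fins}, where we move $k$--dimensional families off any train track polytope of codimension greater than $k$. General position in $\PMF$ is not enough for this, because the passage to $\EL$ removes closed leaves and can move a family back onto the polytope. We show that the laminations responsible form ``fins'' attached to the polytope. These can have large dimension, but they collapse to dimension $n$, and so they can be avoided by engulfing.

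Section~\ref{sec:cobounded} makes the families cobounded without raising the defect. As in \cite{CH2}, we concatenate finitely many models without backtracking in the curve graph. Section~\ref{sec:nobeling} finishes the proof.

\subsection*{Further Questions}
\begin{ques}
Is $\UE$ homeomorphic to $\nu^n$ for every surface?
\end{ques}
This is the analogue of the conjecture of Hensel and Przytycki. What our arguments do not supply for $\UE$ is the bound $\dim\UE\leq n$ and the locally finite $n$--discs property.

\begin{ques}
Does the homeomorphism type of $\Cob_k$, for $k\leq n$, depend on $S$?
\end{ques}

\section{Laminations, and cells in $\PMF$}\label{sec:cells}
Throughout, $n\geq 1$ and $0\leq k\leq n$. Maps are continuous.

\subsection{Ending laminations}
Fix a complete hyperbolic metric of finite area on $S$. We identify $\PMF$ with the set of compactly supported measured geodesic laminations of length one \cite{Levitt}. It has Thurston's piecewise linear structure. A \emph{curve} is a simple closed geodesic. Let $\cG$ be the space of unoriented geodesics in the universal cover $\mathbb H^2$. We say that $\lambda$ \emph{has a leaf in} $\Omega\subset\cG$ if some lift of a leaf of $\lambda$ belongs to $\Omega$. For open $\Omega$ this is an open condition on $\lambda\in\PMF$.

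A measured lamination that crosses every curve is minimal, and its support is an \emph{ending lamination}. The set $\EL$ of these has the quotient topology. For $b\in\EL$, the set $\Delta(b)\subset\PMF$ of measures on $b$ is a simplex of dimension at most $n$ \cite{Papa}. If $\lambda\in\Delta(b)$, then $i(\lambda,\mu)=0$ exactly when $\mu\in\Delta(b)$. If $b_j\to b$, then the sets $\Delta(b_j)$ accumulate only in $\Delta(b)$ \cite[Section~1]{Gabai2}. It follows that $\UE$ embeds in $\EL$ as a $G_\delta$ subset. By \cite{MM,Klarreich}, the space $\EL$ is the Gromov boundary of the curve graph. It is separable, and complete in a visual metric $d_\infty$.

\begin{thm}[Gabai \cite{Gabai2}]\label{thm:gabai}
The space $\EL$ is $(n-1)$--connected and locally $(n-1)$--connected.
\end{thm}

Induction over skeleta gives the two usual consequences.
\begin{enumerate}[(L1)]
\item Given a compact set $K\subset\EL$ and $\epsilon>0$, there is $\delta>0$ as follows. Any map from the vertices of a complex of dimension at most $n$ to $K$, with adjacent vertices sent to $\delta$--close points, extends to a map into $\EL$ under which simplices have diameter less than $\epsilon$.
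\item If $f$ maps a compact polyhedron of dimension less than $n$ to $\EL$, then every map close enough to $f$ is joined to $f$ by a homotopy whose tracks have prescribed small diameter.
\end{enumerate}

Call a closed set $E\subset\EL$ \emph{$k$--negligible} if every map from a compact polyhedron of dimension at most $k$ to $\EL$ is a uniform limit of maps that miss $E$. Call $X\subset\EL$ \emph{$k$--residual} if its complement is a countable union of $k$--negligible sets.

\begin{lem}\label{lem:baire}
Let $X$ be $k$--residual. Then every map from a compact polyhedron of dimension at most $k$ to $\EL$ is a uniform limit of maps into $X$. The space $X$ is Polish, $(k-1)$--connected and locally $(k-1)$--connected.
\end{lem}
\begin{proof}
The first claim is Baire's theorem, and $X$ is Polish because it is a $G_\delta$. Let $f$ map a ball of dimension at most $k$ to $\EL$ and its boundary to $X$. Consider the complete space of maps that agree with $f$ on the boundary. Those that miss a given $k$--negligible set $E\subset\EL\setminus X$ form an open subset. This subset is dense: approximate by a map missing $E$, and restore the boundary values in a thin collar using (L2), with tracks too small to reach $E$. So $f$ can be approximated by maps into $X$ with the same boundary values. Now apply Theorem~\ref{thm:gabai}.
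\end{proof}

For a compact set $E\subset\PMF$ put
\[ Z(E)=\{\mu\in\PMF: i(\lambda,\mu)=0\text{ for some }\lambda\in E\},\qquad Z^2(E)=Z(Z(E)). \]
If $Q$ is a compact polyhedron, we also apply $Z$ to compact subsets of $Q\times\PMF$, in the second coordinate. Since $i$ is continuous, $Z(E)$ is compact and $Z$ is upper semicontinuous. That is, $Z(E')$ lies in a given neighbourhood of $Z(E)$ once $E'$ lies in a small enough neighbourhood of $E$.

We write $G(h)$ for the graph of a map $h:Q\to\PMF$. For $f:Q\to\EL$ we put
\[ G(f)=\{(x,\lambda):\lambda\in\Delta(f(x))\}\subset Q\times\PMF. \]
This set is compact and $Z(G(f))=G(f)$. As $\cW$ runs over the open neighbourhoods of $G(f)$, the sets $\{f':G(f')\subset\cW\}$ form a basis of open neighbourhoods of $f$ in the uniform topology. The next lemma is a form of an approximation result from \cite{Gabai2}.

\begin{lem}\label{lem:lift}
For every $f:Q\to\EL$ and every open $\cW\supset G(f)$, there is a map $h:Q\to\PMF$ with $Z^2(G(h))\subset\cW$.
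\end{lem}
\begin{proof}
By semicontinuity it suffices to put $G(h)$ in a small neighbourhood of $G(f)$. Embed $\PMF$ in the Banach space $C(\PMF)$ by $\lambda\mapsto i(\lambda,\cdot)$. Each $\Delta(b)$ is then convex, and the sphere $\PMF$ is a retract of a neighbourhood. Given $\epsilon>0$, triangulate $Q$ so finely that for each simplex there is a point $y\in Q$ such that all $x$ in the simplex are within $\epsilon$ of $y$ and have $\Delta(f(x))$ within $\epsilon$ of $\Delta(f(y))$. Send each vertex $v$ into $\Delta(f(v))$ and extend affinely. By convexity, the graph of this map lies within $2\epsilon$ of $G(f)$. Compose with the retraction and take $\epsilon$ small.
\end{proof}

\subsection{Train tracks}
All train tracks are birecurrent, and $P(\tau)\subset\PMF$ is the polytope of laminations carried by $\tau$. We use the following facts.
\begin{enumerate}[(T1)]
\item The bi-infinite train paths of $\tau$ define a closed, $\pi_1(S)$--invariant set $\cG(\tau)\subset\cG$. A measured lamination lies in $P(\tau)$ exactly when all its leaves lift into $\cG(\tau)$ \cite[Sections~1.5--1.7]{PH}.
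\item The polytopes of the standard tracks of a pants decomposition form a finite cell decomposition $\cK_0$ of $\PMF$ \cite[Sections~2.6--2.8]{PH}.
\item If two tracks carry $\lambda$, then both carry a track on which $\lambda$ has positive weights \cite[Sections~2.3 and~2.8]{PH}. Its cone of weights embeds linearly in theirs.
\item For a curve $\alpha$, the function $i(\cdot,\alpha)$ is convex and piecewise linear on the cone of weights of $\tau$ \cite[Appendix~A]{Mirzakhani}. It is linear if $\alpha$ hits $\tau$ efficiently, which holds if $\tau$ is a sufficiently fine approximation of a given ending lamination.
\end{enumerate}

\begin{lem}\label{lem:defect}
For $b\in\EL$, the least value of $\dim P(\tau)$ over all tracks $\tau$ carrying $b$ is $2n+1-\df(b)$.
\end{lem}
\begin{proof}
We may assume that $b$ runs over every branch of $\tau$. The complementary regions of $\tau$ are then discs and once-punctured discs. Define $s(\tau)$ and $\omega(\tau)$ as for laminations. By \cite[Section~2.1]{PH}, the cone of weights has dimension
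\[ -\chi(\tau)+\omega(\tau)=2g-2+p+s(\tau)+\omega(\tau). \]
The regions of $b$ arise from those of $\tau$ by joining some pairs of cusps along strips, and each strip lowers $s$ by one. If there is no strip, then leaves that are adjacent within a branch are asymptotic, so an orientation of $b$ orients $\tau$. In either case $s(b)+\omega(b)\leq s(\tau)+\omega(\tau)$. Equality holds for a track obtained by collapsing a thin neighbourhood of $b$.
\end{proof}

List the curves as $\alpha_1,\alpha_2,\dots$. Let $\cK_j$ be the subdivision of $\cK_0$ into the domains of linearity of the convex function $\sum_{l\leq j}i(\cdot,\alpha_l)$ and their faces. Each summand is convex, hence linear on the cone over every cell of $\cK_j$. In particular $\cK_{j+1}$ subdivides $\cK_j$.

\begin{lem}\label{lem:cells}
Let $b\in\EL$.
\begin{enumerate}
\item Any neighbourhood of $\Delta(b)$ contains all closed cells of $\cK_j$ that meet $\Delta(b)$, once $j$ is large.
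\item Suppose that $\tau$ carries $b$ and $\dim P(\tau)=2n+1-\df(b)$. For every $j$, some neighbourhood of $\Delta(b)$ in $P(\tau)$ lies in a single open cell of $\cK_j$. This cell has dimension at least $2n+1-\df(b)$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $\lambda_j$ and $\mu_j$ lie in a common closed cell of $\cK_j$. Along a subsequence they lie in one cell of $\cK_0$ and converge to some $\lambda$ and $\mu$. Let $\zeta$ be the sum of the weights of $\lambda$ and $\mu$ on the corresponding track. Then $i(\zeta,\cdot)=i(\lambda,\cdot)+i(\mu,\cdot)$ on curves, and so on all measured laminations. Evaluating at $\zeta$ gives $i(\lambda,\zeta)=0$. Evaluating at $\lambda$ then gives $i(\mu,\lambda)=0$. This proves (1).

Let $\lambda\in\Delta(b)$. By (T3) and (T4) there is a track $\tau'$, carried by $\tau$ and by a standard track, on which $\lambda$ is positive and the functions $i(\cdot,\alpha_l)$, $l\leq j$, are linear. The relative interior of $P(\tau')$ therefore lies in one open cell of $\cK_j$. By Lemma~\ref{lem:defect} it has the same dimension as $P(\tau)$, so it is a neighbourhood of $\lambda$ in $P(\tau)$. Since $\Delta(b)$ is connected, (2) follows.
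\end{proof}

\section{Discs by removing closed leaves}\label{sec:markers}
In this section $Q$ is a compact polyhedron of dimension at most $n$. We replace a map $Q\to\PMF$ by a map $Q\to\EL$ whose values have leaves in prescribed sets of geodesics.

\subsection{Markers}
For open $\Omega\subset\cG$, let $N(\lambda,\Omega)$ be the supremum, over the leaves of $\lambda$, of the number of lifts of that leaf in $\Omega$.

\begin{lem}\label{lem:count}
Let $\lambda\in\PMF$.
\begin{enumerate}
\item The function $N(\cdot,\Omega)$ is lower semicontinuous.
\item If a non-closed leaf of $\lambda$ has a lift in $\Omega$, then $N(\lambda,\Omega)=\infty$.
\item Suppose that a closed leaf $\beta$ of $\lambda$ has a lift in $\Omega$, and let $j<\infty$. Then every $\lambda'$ close enough to $\lambda$ either has $\beta$ as a leaf or has $N(\lambda',\Omega)>j$.
\end{enumerate}
\end{lem}
\begin{proof}
For a geodesic, having finitely many given translates distinct and in $\Omega$ is an open condition. This gives (1). A non-closed leaf is dense in a minimal component without isolated leaves, which gives (2). For (3), let $t$ generate the stabiliser of the lift $\tilde\beta\in\Omega$. Every $\lambda'$ near $\lambda$ has a lifted leaf $\ell$ with $\ell,t\ell,\dots,t^j\ell\in\Omega$. These are distinct unless $\ell=\tilde\beta$.
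\end{proof}

A \emph{box} is the set of geodesics joining two open intervals of $\partial\mathbb H^2$ with disjoint closures. Boxes form a basis of $\cG$ and have compact closure. Disjoint geodesics in a box are linearly ordered, and a geodesic that separates two members of a box belongs to the box.

For a multicurve $\sigma$, possibly empty, put $B_\sigma=\{\lambda\in\PMF:i(\lambda,\sigma)=0\}$. A \emph{piece} of $\sigma$ is a component $Y$ of $S\setminus\sigma$ that is not a pair of pants. A \emph{probe} in $Y$ is an immersed geodesic segment $a$ which either has interior in $Y$ and endpoints on $\sigma$, or runs twice around a curve in $Y$. Let $\Omega_a\subset\cG$ be the open set of geodesics crossing the interior of a fixed lift of $a$. A geodesic in $S$ \emph{crosses $a$ $j$ times} if it has $j$ lifts in $\Omega_a$.

\begin{defin}\label{def:marker}
A \emph{marker} is a set $\mm$ of simple complete geodesics in $S$ with two properties.
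\begin{enumerate}[i)]
\item The set $O(\mm)$ of all $\lambda\in\PMF$ with a leaf in $\mm$ is open.
\item Suppose that $\gamma\in\mm$ is a component of a multicurve $\sigma$ and is adjacent to a piece $Y$ of $\sigma$. Then there are a probe $a$ in $Y$ and a number $M$ such that every simple geodesic in $Y$ crossing $a$ more than $M$ times belongs to $\mm$.
\end{enumerate}
\end{defin}

\begin{lem}\label{lem:markers}
The following sets of simple geodesics are markers.
\begin{enumerate}[(a)]
\item Those that cross a multicurve $\sigma'$.
\item Those that cross $\sigma'$, or cross $a'$ more than $j$ times, or belong to $\cB$. Here $a'$ is a probe in a piece of $\sigma'$, $j\geq0$, and $\cB$ is a set of curves crossing $a'$.
\item Those that have more than $j$ lifts in $V$, or belong to $\cB$. Here $V$ is a box, $j\geq2$, and $\cB$ is a set of curves that each have at least three lifts in $V$.
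\end{enumerate}
\end{lem}
\begin{proof}
Openness follows from Lemma~\ref{lem:count}. Let $\gamma,\sigma,Y$ be as in ii).

Consider (a) and (b). If $\sigma'$ meets $Y$, a component of $\sigma'\cap Y$ gives a probe, and $M=0$ works. Otherwise $\gamma$ does not cross $\sigma'$. Then we are in case (b), and $\gamma$ crosses $a'$. Since $a'$ either ends on $\sigma'$ or runs twice around a curve, it has a subsegment that starts on $\gamma$, runs through $Y$ and ends on $\sigma$. Take this as the probe, with $M=j$.

In case (c), $\gamma$ has lifts $\gamma_1,\gamma_2,\gamma_3\in V$ with $\gamma_2$ in the middle. Some lift $\tilde Y$ of $Y$ is adjacent to $\gamma_2$, say on the side of $\gamma_3$. Another boundary line $\gamma'$ of $\tilde Y$ equals $\gamma_3$ or separates $\gamma_2$ from $\gamma_3$. Let $a$ be the projection of the shortest segment from $\gamma_2$ to $\gamma'$. A geodesic in $\tilde Y$ crossing this segment separates $\gamma_2$ from $\gamma_3$, so it lies in $V$. Thus $M=j$ works.
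\end{proof}

\subsection{Avoiding multicurves}
A \emph{constraint} on $h:Q\to\PMF$ is a condition $h(A)\subset O(\mm)$, where $A\subset Q$ is closed and $\mm$ is a marker. We say that a property \emph{can be arranged} if, whenever some map satisfies a finite list of constraints, some map satisfies the same list and has the property. If a property is itself a constraint, we may add it to the list once it holds. So finitely many such properties can be arranged simultaneously.

\begin{prop}\label{prop:avoid}
For every nonempty multicurve $\sigma$, it can be arranged that $h$ misses $B_\sigma$.
\end{prop}

We prove this together with the following lemma. The conclusions of both are constraints, by Lemma~\ref{lem:markers}.

\begin{lem}\label{lem:raise}
Let $\sigma$ be a multicurve, possibly empty. Assume Proposition~\ref{prop:avoid} for multicurves with more components than $\sigma$, and let $M<\infty$.
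\begin{enumerate}
\item For a probe $a$ in a piece $Y$ of $\sigma$, it can be arranged that $N(h(x),\Omega_a)>M$ whenever $h(x)\in B_\sigma$.
\item Suppose that $\sigma=\emptyset$ and that the list contains the constraint $N(h(\cdot),V)\geq3$ on $A$, for a box $V$. Then it can be arranged that $N(h(\cdot),V)>M$ on $A$.
\end{enumerate}
\end{lem}
\begin{proof}
We begin with (1) for $M=0$. It suffices to find a curve $\beta\subset Y$ such that every $\lambda\in B_\sigma$ not crossing $a$ lies in $B_{\sigma\cup\beta}$. If $a$ runs around a curve, take that curve. Otherwise take a thin regular neighbourhood, in the completion of $Y$, of $a$ and the boundary circles containing its endpoints. Every curve homotopic into this neighbourhood has zero intersection with all such $\lambda$. If one of its boundary components is essential and nonperipheral in $Y$, it gives $\beta$. If not, then the complement of the neighbourhood consists of discs, once-punctured discs and collars, because the geodesic arc $a$ is not homotopic into the boundary. In that case any curve in $Y$ will do.

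Now we raise the count by one. Write $(A,\Omega)=(Q,\Omega_a)$ in case (1) and $\Omega=V$ in case (2). Suppose that $N(\cdot,\Omega)\geq j$ on $h(A)\cap B_\sigma$, where $j\geq1$ in case (1) and $j\geq3$ in case (2). The subset $C$ where equality holds is compact. By Lemma~\ref{lem:count}, each $\lambda\in C$ has a closed leaf $\beta$ with $j$ lifts in $\Omega$, and all nearby points of $C$ have $\beta$ as a leaf. So there is a finite set $\cB$ of such curves with the following property: every $\lambda\in h(A)$ crosses $\sigma$, or has $N(\lambda,\Omega)>j$, or has a leaf in $\cB$. This is a constraint by Lemma~\ref{lem:markers}, and we add it to the list. For $\beta\in\cB$, the multicurve $\sigma\cup\beta$ has more components than $\sigma$. Arrange that $h$ misses all the sets $B_{\sigma\cup\beta}$. The added constraint then gives $N(\cdot,\Omega)>j$ on $h(A)\cap B_\sigma$.
\end{proof}

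\begin{proof}[Proof of Proposition~\ref{prop:avoid}]
We use downward induction on the number of components. If $\sigma$ is a pants decomposition, then $B_\sigma$ is an $n$--simplex. Since $n+\dim Q<2n+1$ and constraints are open conditions, general position applies.

Otherwise choose a piece $Y$ and a component $\gamma$ of $\sigma$ adjacent to it. Let the constraints be $h(A_l)\subset O(\mm_l)$. For each $l$ with $\gamma\in\mm_l$, Definition~\ref{def:marker} provides a probe in $Y$ and a number. Apply Lemma~\ref{lem:raise}(1) to all of these and to one further probe in $Y$. Put $C=h^{-1}(B_\sigma)$ for the resulting map. For $x\in C$, the lamination $h(x)$ has a leaf in $Y$. For $x\in C\cap A_l$, it has a leaf in $\mm_l$ other than $\gamma$.

Take Dehn--Thurston coordinates for a pants decomposition containing $\sigma$ \cite[Section~3.1]{PH}. For each pants curve, combine the intersection number $m$ and twist $t$ into $z=(m+\sqrt{-1}\,t)^2$. This gives a homeomorphism from the space of measured laminations, including $0$, to $\mathbb C^{n+1}$. We have $i(\lambda,\gamma)=0$ exactly when $z_\gamma\in(-\infty,0]$. In that case multiplying $z_\gamma$ by $r\in[0,1]$ only lowers the weight of the closed leaf $\gamma$.

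Thus, for $x\in C$, multiplying the coordinate $z_\gamma$ of $h(x)$ by any $r\in[0,1]$ gives a nonzero lamination that obeys the constraints at $x$. By compactness the same holds for $x$ in an open set $U\supset C$. Choose $r:Q\to[0,1]$ equal to $0$ on $C$ and to $1$ outside $U$. Define $h'(x)$ by replacing $z_\gamma$ with $r(x)z_\gamma+\epsilon$ and projectivising. For small $\epsilon>0$ the constraints hold. If $h'(x)\in B_\sigma$, then $r(x)z_\gamma$ is a negative real number, and $h(x)$ does not cross the other components of $\sigma$. So $x\in C$ and $r(x)>0$, which is impossible.
\end{proof}

\subsection{Passing to the limit}
\begin{prop}\label{prop:limit}
Let $h:Q\to\PMF$. Suppose that $A_1,\dots,A_r\subset Q$ are closed, that $V_1,\dots,V_r$ are boxes, and that $N(h(\cdot),V_l)\geq3$ on $A_l$. Then there is a map $f:Q\to\EL$ such that $f(x)$ has a leaf in $V_l$ for all $x\in A_l$.
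\end{prop}
\begin{proof}
By compactness the hypothesis also holds for boxes $V_l'$ with closure in $V_l$. We construct maps $h_j$ satisfying increasing finite lists of constraints. Some constraints of the form ``$N(h(\cdot),V)\geq3$ on $A$'' will be called \emph{principal}. We start with the principal constraints $(A_l,V'_l)$. Stage $j$ has two steps.

First, use Lemma~\ref{lem:raise}(1) with $\sigma=\emptyset$ to arrange that every $h(x)$ has a leaf with three lifts crossing a fixed lift $\tilde\alpha_j$ of $\alpha_j$. These lie in a box $V$ whose closure consists of geodesics crossing $\tilde\alpha_j$. Cover $Q$ by finitely many closed sets on each of which one such box works, and add the resulting constraints as principal ones.

Second, for every principal constraint $(A,V)$, use Lemma~\ref{lem:raise}(2) to arrange that $N(h(\cdot),V)\geq3j$ on $A$. Group $3j$ lifts of a leaf into consecutive triples. This gives $j$ boxes in $V$ with disjoint closures, each containing three of the lifts. Cover $A$ by finitely many closed sets on each of which the same $j$ boxes work, and add these constraints too. The resulting map is $h_j$.

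Let $\hat K$ be the compact set of all subsequential limits of sequences $h_j(x_j)$. Let $\hat K_l$ be the compact subset obtained with $x_j\in A_l$. Consider such a limit $\lambda$, and pass to a subsequence along which the supports of $h_j(x_j)$ have a Hausdorff limit $\Lambda$. The lamination $\Lambda$ consists of finitely many minimal sublaminations, with union $\Lambda_0$, and finitely many isolated leaves \cite[Section~I.4.2]{CEG}. The support of $\lambda$ lies in $\Lambda_0$.

Suppose that $(A,V)$ is principal and that $x_j\in A$ infinitely often along the subsequence. The constraints from the second step show that $\Lambda$ has arbitrarily many lifted leaves in the compact set $\overline V$. These accumulate at a leaf that is not isolated, so $\Lambda_0$ has a leaf in $\overline V$. By the first step, $\Lambda_0$ therefore crosses every curve. It supports a transverse measure, so it is an ending lamination and equals the support of $\lambda$. If the $x_j$ lie in $A_l$, it has a leaf in $V_l$.

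Let $K$ and $K_l$ be the compact images of $\hat K$ and $\hat K_l$ in $\EL$. Choose $\epsilon>0$ so that every point within $2\epsilon$ of $K_l$ has a leaf in $V_l$. Take $\delta<\epsilon$ from (L1), and choose $\eta>0$ so that $3\eta$--close points of $\hat K$ have $\delta$--close supports. For large $j$, the sets $h_j(Q)$ and $h_j(A_l)$ lie within $\eta$ of $\hat K$ and $\hat K_l$. Triangulate $Q$ so that the images of simplices under $h_j$ have diameter less than $\eta$. Send each vertex $v$ to the support of a point of $\hat K$ within $\eta$ of $h_j(v)$, and extend by (L1). The extension maps $A_l$ to within $2\epsilon$ of $K_l$.
\end{proof}

For open $\Omega\subset\cG$ define the closed set
\[ F(\Omega)=\{\lambda\in\PMF: N(\lambda,V)\leq2\text{ for every box }V\subset\Omega\}. \]
Note that $F(\cG)$ is empty, since every leaf crosses some curve.

\begin{cor}\label{cor:project}
Suppose that $h:Q\to\PMF$ misses $F(\Omega)$, and that $\cW\supset Z^2(G(h))$ is open. Then there is a map $f:Q\to\EL$ with $G(f)\subset\cW$ such that every $f(x)$ has a leaf in $\Omega$.
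\end{cor}
\begin{proof}
Both hypotheses survive small perturbations of $h$. The weighted multicurves form a countable union of $n$--simplices. By general position and Baire's theorem, we may therefore assume that every $h(x)$ has a non-closed leaf. Let $\ell$ be a lift of it. A measured lamination that does not cross $\ell$ has zero intersection with the minimal component containing this leaf, so it lies in $Z^2(h(x))$. A limit of laminations with leaves converging to $\ell$ does not cross $\ell$. Hence there are a box $V\ni\ell$ and a closed neighbourhood $A$ of $x$ such that $A\times\{\lambda\}\subset\cW$ for every $\lambda$ with a leaf in $V$. After shrinking $A$, Lemma~\ref{lem:count} gives $N(h(\cdot),V)\geq3$ on $A$, and also $N(h(\cdot),V')\geq3$ on $A$ for some box $V'\subset\Omega$. Take a finite cover by such sets $A$ and apply Proposition~\ref{prop:limit}.
\end{proof}

\begin{cor}\label{cor:points}
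Every point $b\in\EL$ is $n$--negligible.
\end{cor}
\begin{proof}
Let $\Omega$ be the set of geodesics that are not lifted leaves of $b$. By Lemma~\ref{lem:count}(2), $F(\Omega)$ is contained in the union of $\Delta(b)$ and the weighted multicurves. This is a countable union of simplices of dimension at most $n$. Perturb the map given by Lemma~\ref{lem:lift} to miss it, and apply Corollary~\ref{cor:project}.
\end{proof}

\section{Discs of small defect, and fins of train tracks}\label{sec:fins}
This section proves that the defect behaves like a codimension inside $\EL$.

\begin{thm}\label{thm:fins}
If $\dim P(\tau)\leq 2n-k$, then the set of ending laminations carried by $\tau$ is $k$--negligible. Consequently $\EL_k$ is $k$--residual.
\end{thm}

We use the elementary step of engulfing (see \cite{Stallings}).
\begin{enumerate}
\item[(E)] Let $J$ be a compact polyhedron in a piecewise linear manifold without boundary, and suppose that $J$ collapses to $J_0$. Let $U\supset J_0$ and $U'\supset J\setminus J_0$ be open. Then some homeomorphism $e$ of the manifold with compact support in $U'$ satisfies $e(U)\supset J$.
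\end{enumerate}
One proves this by undoing the elementary collapses one at a time. At each step one stretches the open set across the new simplex towards its free face, keeping the preceding polyhedron fixed.

\begin{proof}[Proof of Theorem~\ref{thm:fins}]
There are countably many tracks up to isotopy, so the second statement follows from the first and Lemma~\ref{lem:defect}. The set in the first statement is closed. Put $\Omega=\cG\setminus\cG(\tau)$ and $F=F(\Omega)$. Let $f:Q\to\EL$ be given, with $Q$ compact and $\dim Q\leq k$. By Corollary~\ref{cor:project} and the semicontinuity of $Z$, it suffices to find maps $h:Q\to\PMF\setminus F$ with graphs in arbitrarily small neighbourhoods of $G(f)$.

\smallskip
\textit{Decomposing $F$ into fins.} Let $\lambda\in F$. By Lemma~\ref{lem:count}(2), the leaves of $\lambda$ that lift into $\Omega$ are closed. They form a multicurve $\sigma(\lambda)$, and the rest of $\lambda$ is carried by $\tau$. Lemma~\ref{lem:count}(3), applied to boxes in $\Omega$, shows that $\sigma(\lambda)\subset\sigma(\lambda')$ for all $\lambda'\in F$ near $\lambda$. Hence the sets
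\[ F_r=\{\lambda\in F:\sigma(\lambda)\text{ has at most }r\text{ components}\} \]
are closed, with $F_0=P(\tau)$ and $F_{n+1}=F$. For a multicurve $\sigma$ with $r\geq1$ components, the \emph{fin}
\[ F_\sigma=\{\lambda\in F:\sigma(\lambda)=\sigma\} \]
is open in $F_r$. These fins partition $F_r\setminus F_{r-1}$.

\smallskip
\textit{Collapsing a fin.} Suppose that $F_\sigma\neq\emptyset$. Let $\Delta_\sigma$ be the simplex of measures on $\sigma$, and put $C_\sigma=P(\tau)\cap B_\sigma$. This is the zero set of a nonnegative convex piecewise linear function, by (T4). So $C_\sigma$ is empty or a convex polytope. No lamination in $C_\sigma$ has a component of $\sigma$ as a leaf. The disjoint unions of laminations from $C_\sigma$ and $\Delta_\sigma$ therefore form an embedded join $J_\sigma=C_\sigma*\Delta_\sigma\subset B_\sigma$. It is piecewise linear, since in Dehn--Thurston coordinates adapted to $\sigma$ its cone is the product of the cone over $C_\sigma$ and an orthant.

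Membership of $F$ is a condition on individual leaves. Thus $J_\sigma\subset F$, and
\[ F_\sigma=J_\sigma\setminus(C_\sigma*\partial\Delta_\sigma),\qquad C_\sigma*\partial\Delta_\sigma\subset F_{r-1}. \]
If $C_\sigma$ is empty, put $D_\sigma=\Delta_\sigma$. Otherwise collapse $C_\sigma$ to a point $c$ and put $D_\sigma=c*\Delta_\sigma$. In the second case $\sigma$ is not a pants decomposition, so $r\leq n$. In both cases $\dim D_\sigma\leq n$. Joining each elementary collapse of $C_\sigma$ with $\Delta_\sigma$ shows that
\begin{equation}\label{eq:collapse}
J_\sigma\text{ collapses to }(C_\sigma*\partial\Delta_\sigma)\cup D_\sigma.
\end{equation}

\smallskip
\textit{Moving off the fins.} We show by induction on $r$ that every open $\cW\supset G(f)$ contains the graph of a map missing $F_r$. For $r=0$ this follows from Lemma~\ref{lem:lift} and general position, as $\dim Q+\dim P(\tau)\leq2n$.

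Let $r\geq1$. By induction and semicontinuity there is a map $h$ missing $F_{r-1}$ with $Z^2(G(h))\subset\cW$. The compact set $h(Q)\cap F_r$ meets only finitely many fins, say $F_\sigma$ for $\sigma\in\Sigma$. The rest of $F_r$ is closed. After a small perturbation, $h$ still misses this rest, still has $Z^2(G(h))\subset\cW$, and also misses $D_\sigma$ for $\sigma\in\Sigma$.

Each fin is open in $F_r$, and the fins are disjoint. So for any $\epsilon>0$ there are disjoint open sets $U_\sigma\subset\PMF$, $\sigma\in\Sigma$, such that $U_\sigma\cap F_r=F_\sigma$ and $U_\sigma$ lies within $\epsilon$ of $B_\sigma$. Apply (E) to \eqref{eq:collapse}, with $U=\PMF\setminus h(Q)$ and $U'=U_\sigma$. Let $e$ be the product of the resulting homeomorphisms, whose supports are disjoint. Then $h'=e^{-1}h$ misses $F_r$.

For each $x$, either $h'(x)=h(x)$ or both points lie within $\epsilon$ of the same $B_\sigma$. We have $B_\sigma\subset Z^2(\lambda)$ for every $\lambda\in B_\sigma$. By semicontinuity, $G(h')\subset\cW$ once $\epsilon$ is small. This completes the induction.
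\end{proof}

\section{Cobounded discs}\label{sec:cobounded}
We now improve the approximations so that they are cobounded. In this section polyhedra are locally finite, but need not be compact.

\begin{thm}\label{thm:approx}
Let $Q$ be a polyhedron of dimension at most $k$. For all maps $f:Q\to\EL$ and $\epsilon:Q\to(0,\infty)$, there is a map $f':Q\to\Cob_k$ with $d_\infty(f(x),f'(x))<\epsilon(x)$ for all $x$.
\end{thm}

Let $d$ be the metric on the curve graph, let $o$ be a base curve, and write $(x\cdot y)_w$ for the Gromov product based at $w$. We take $d_\infty$ to be defined on the union of the curve graph and $\EL$. There it satisfies the triangle inequality and is comparable to $e^{-\kappa(x\cdot y)_o}$ for some $\kappa>0$ \cite[Section~5]{Vaisala}. A sequence of curves converges to $b\in\EL$ exactly when its accumulation points in $\PMF$ lie in $\Delta(b)$ \cite{Klarreich}.

Let $\cT$ be Teichm\"uller space, and let $\pi(X)$ be a shortest curve on $X\in\cT$. The assignment $\pi$ is coarsely Lipschitz and coarsely equivariant under the mapping class group $\Mcg$. It sends Teichm\"uller geodesics uniformly close to geodesics of the curve graph \cite{MM}. We write $\gtrsim$ and $\lesssim$ for inequalities up to an additive constant. These constants depend only on $S$ and on choices made once and for all. They never depend on $Q$, or on the parameter $L$ used below.

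\subsection{Labellings by mapping classes}
We need a retraction to the thick part, as in \cite{JW}, that barely moves points in the curve graph.

\begin{lem}\label{lem:retract}
There is a $\Mcg$--equivariant map $\rho$ from $\cT$ to a thick part of $\cT$ with $d(\pi X,\pi\rho X)\leq1$ for all $X$.
\end{lem}
\begin{proof}
Choose $\epsilon_0$ so that curves of length at most $2\epsilon_0$ never cross. Let $\chi\geq0$ be smooth, equal to $1$ on $(0,\epsilon_0]$ and to $0$ on $[2\epsilon_0,\infty)$. Consider the invariant vector field $\sum_\alpha\chi(\ell_\alpha)\nabla\ell_\alpha$, formed from the Weil--Petersson gradients of the length functions. By Riera's formula \cite{Riera}, we have $\langle\nabla\ell_\alpha,\nabla\ell_\beta\rangle\geq0$ for disjoint curves, and $\|\nabla\ell_\alpha\|^2\geq\frac2\pi\ell_\alpha$. Along the flow, lengths at most $2\epsilon_0$ therefore do not decrease, and lengths at most $\epsilon_0$ grow at least exponentially. Thick parts are cocompact, so the flow exists for all positive times. Stop it when the systole is first at least $\epsilon_0$. The stopping time is continuous. If it is positive, a shortest curve at the endpoint had length at most $\epsilon_0$ at the start, so it does not cross $\pi X$.
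\end{proof}

Fix $X_0\in\cT$ and $R$ such that $\rho(\cT)$ lies within $R$ of the orbit of $X_0$. Let $\Theta\subset\Mcg$ be the finite set of elements moving $X_0$ by at most $2R+1$. A \emph{labelling} of $Q$ consists of a triangulation with ordered vertices and elements $u(v)\in\Mcg$ for its vertices, such that $u(v)^{-1}u(v')\in\Theta$ when $v$ and $v'$ are adjacent. For $x\in Q$, let $u(x)$ be the label of the first vertex of the open simplex containing $x$.

\begin{lem}\label{lem:label}
Suppose that $Q$ is triangulated, that $\dim Q\leq n$, and that a point $Y(v)\in\cT$ is given for each vertex. Then $Q$ has a labelling $u$ with the following properties, in which $v$ runs over the vertices of the given open simplex containing $x$.
\begin{enumerate}
\item For all curves $w$ and all $b\in\EL$, we have $(u(x)o\cdot b)_w\gtrsim\min_v(\pi Y(v)\cdot b)_w$.
\item If all $Y(v)$ are within $r$ of $\theta X_0$, where $\theta\in\Mcg$, then $\theta^{-1}u(x)$ lies in a finite set depending only on $r$.
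\end{enumerate}
\end{lem}
\begin{proof}
Order the vertices. Extend $Y$ over the simplices by induction on dimension, coning from the first vertex along Teichm\"uller geodesics. Subdivide until the images of simplices under $\rho Y$ have diameter at most $1$. Label each new vertex $v'$ so that $u(v')X_0$ is within $R$ of $\rho Y(v')$. By Lemma~\ref{lem:retract}, $u(x)o$ is a bounded distance from $\pi Y(x)$. By hyperbolicity, the Gromov product with $b$ along a geodesic is at least its minimum at the endpoints, up to a constant. Applying this at most $n$ times gives (1). In (2), the point $\theta^{-1}Y(x)$ lies in a compact set depending only on $r$. Hence so does $\theta^{-1}\rho Y(x)$, and the action is proper.
\end{proof}

The next lemma chooses continuously a direction that leads away from $o$.

\begin{lem}\label{lem:directions}
There are a compact set $K\subset\EL_k$ and a number $c$ with the following property. For every labelling $u$ of a polyhedron $Q$ of dimension at most $k$, there is a map $\phi:Q\to\EL_k$ such that
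\[ u(x)^{-1}\phi(x)\in K\quad\text{and}\quad(o\cdot\phi(x))_{u(x)o}\leq c\quad\text{for all }x\in Q. \]
\end{lem}
\begin{proof}
For $j\leq k$ we choose a finite set $\mathcal L_j$ of maps from the standard $j$--simplex to $\EL_k$ and a number $\eta_j>0$, both independent of $Q$ and $u$. At the same time we define $\phi$ on the $j$--skeleton. On a $j$--simplex whose first vertex has label $\theta$, we require that $\theta^{-1}\phi\in\mathcal L_j$, and that the image of this map has $d_\infty$--distance at least $\eta_j$ from the curve $a=\theta^{-1}o$. The union $K$ of the images of all the models then works.

For $j=0$, take two distinct points of $\EL_k$ and let $\eta_0$ be half their distance. Now let $j\geq1$. The restriction $\psi$ of $\theta^{-1}\phi$ to the boundary of a $j$--simplex is made of $\Theta$--translates of members of $\mathcal L_{j-1}$. So $\psi$ belongs to a fixed finite set. Its image has distance at least $\eta$ from $a$, where $\eta>0$ depends only on $\eta_{j-1}$ and $\Theta$.

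By Theorem~\ref{thm:fins}, Corollary~\ref{cor:points} and Lemma~\ref{lem:baire}, the spaces $\EL_k$ and $\EL_k\setminus\{b\}$ are $(k-1)$--connected. For each possible $\psi$, choose an extension $\psi_0$ over the simplex with values in $\EL_k$. Let $C$ be the compact set of points of its image at distance at least $\eta/2$ from the image of $\psi$. For $b\in C$, choose an extension $\psi_b$ with values in $\EL_k\setminus\{b\}$, and let $3r_b$ be the distance from $b$ to its image. Cover $C$ by finitely many of the balls $B(b,r_b)$. Put $\psi_0$ and the corresponding $\psi_b$ into $\mathcal L_j$. Choose $\eta_j$ less than $\eta/2$ and less than all the radii used, for all $\psi$.

If the image of $\psi_0$ has distance at least $\eta_j$ from $a$, we use $\psi_0$. Otherwise $a$ is within $\eta_j$ of a point of that image. This point lies in $C$, hence in one of the chosen balls $B(b,r_b)$. The image of $\psi_b$ then has distance at least $r_b>\eta_j$ from $a$, and we use $\psi_b$.
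\end{proof}

\subsection{Recognising cobounded foliations of small defect}
\begin{lem}\label{lem:criterion}
For every compact $K\subset\EL_k$ and every $c'$ there is $\eta>0$ with the following property. Suppose that $b\in\EL$ and $u_0,u_1,\ldots\in\Mcg$ satisfy:
\begin{enumerate}[i)]
\item $u_j^{-1}u_{j+1}$ takes finitely many values, and $d(o,u_jo)\to\infty$;
\item $(o\cdot b)_{u_jo}\leq c'$ for all $j$;
\item $d_\infty(u_j^{-1}b,K)\leq\eta$ for all $j$.
\end{enumerate}
Then $b\in\Cob_k$.
\end{lem}
It will matter that $\eta$ does not depend on the finite set in i).
\begin{proof}
Call $\lambda,\mu\in\PMF$ \emph{transverse} if $Z(\lambda)\cap Z(\mu)=\emptyset$. This is an open condition. A transverse pair gives the vertical and horizontal foliations of a unique marked quadratic differential $q(\lambda,\mu)$, which depends continuously on the pair \cite{GM}. Recall that $\lambda$ and $\mu$ have length one.

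For a quadratic differential $q$, let $s(q)$ count the zeros away from the punctures. Put $\omega(q)=1$ if $q$ is a square and $\omega(q)=0$ otherwise, and define $\df(q)$ by the same formula as before. Under a small perturbation $s$ does not decrease, and if $s$ is unchanged then so is $\omega$. Thus $\df(q)\leq k$ is an open condition.

Suppose that the vertical foliation of $q$ has support $b'\in\EL$. The zeros, punctures and vertical saddle connections form a forest, whose components correspond to the complementary regions of $b'$. The lamination $b'$ is orientable exactly when the vertical foliation is orientable off this forest. So either $s(b')<s(q)$, or there is no vertical saddle connection and both $s$ and $\omega$ agree for $b'$ and $q$. In both cases $\df(q)\leq\df(b')$.

\smallskip
\textit{Choosing $\eta$.} Consider the pairs $(\lambda,a)$ where $\lambda\in\Delta(b')$, $d_\infty(b',K)\leq\eta$, and $a$ is a curve with $(a\cdot b')_o\leq c'$. Let $\Pi_\eta$ be the closure of this set in $\PMF\times\PMF$. If $(\lambda,\mu)$ lies in every $\Pi_\eta$, then $\lambda\in\Delta(b')$ for some $b'\in K$. Moreover $\mu\notin\Delta(b')$, since otherwise the approximating curves would converge to $b'$, against the bound $c'$. Hence $\lambda$ and $\mu$ are transverse and $\df(q(\lambda,\mu))\leq k$. By compactness we can fix $\eta$ so that both statements hold on $\Pi_\eta$. The set $\mathcal Q=q(\Pi_\eta)$ is compact.

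\smallskip
\textit{Coboundedness.} Let $\lambda\in\Delta(b)$. By ii) and iii), the differentials $q_j=q(u_j^{-1}\lambda,u_j^{-1}o)$ lie in $\mathcal Q$. Each $u_jq_j$ is obtained from $q(\lambda,o)$ by rescaling the two transverse measures. So its underlying surface $X_j'$ lies on the Teichm\"uller geodesic of $q(\lambda,o)$. The lengths of the curves $u_j^{-1}o$ tend to infinity by i), so the factor multiplying the measure of $o$ tends to zero. The areas are bounded below, so the factor multiplying $\lambda$ tends to infinity. Thus the $X'_j$ go to infinity along the ray with vertical foliation $\lambda$. They are a bounded distance from the points $u_jX_0$, and by i) consecutive ones are a bounded distance apart. The ray is therefore bounded in moduli space, and $b\in\Cob$.

\smallskip
\textit{The defect.} Pass to a subsequence with $q_j\to q\in\mathcal Q$. Vertical saddle connections are measured by the horizontal foliation, so their lengths in $q_j$ tend to zero. Hence each component of the forest of $q_j$ shrinks to a point. Every unpunctured zero of $q$ is a limit of zeros of the $q_j$, so $s(q)\leq s(b)$. Suppose that equality holds and that $q$ is a square. Take small discs around the zeros and punctures of $q$. For large $j$, each disc contains exactly one component of the forest of $q_j$, and the vertical foliation of $q_j$ is orientable outside the discs. It is then orientable off the forest, so $b$ is orientable. In all cases $s(q)+\omega(q)\leq s(b)+\omega(b)$, which gives $\df(b)\leq\df(q)\leq k$.
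\end{proof}

\subsection{The iteration}
\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Fix $K$ and $c$ as in Lemma~\ref{lem:directions}, and let $L$ be large. By compactness there is a finite set $\mathcal Y\subset\cT$ such that each $b\in K$ has $(\pi Y\cdot b)_o\geq L$ for some $Y\in\mathcal Y$.

Given a labelling $u_j$ of $Q$, we construct another one. Take $\phi_j$ from Lemma~\ref{lem:directions}. Subdivide so finely that $(\phi_j(x)\cdot\phi_j(v))_{u_j(x)o}\geq L$ whenever $x$ and $v$ lie in a common simplex. For each vertex $v$ of the subdivision, choose $Y\in\mathcal Y$ for the point $u_j(v)^{-1}\phi_j(v)\in K$ and put $Y(v)=u_j(v)Y$. Let $u_{j+1}$ be the labelling given by Lemma~\ref{lem:label}. Starting from any $u_0$, we obtain a sequence of labellings.

Fix $x$ and put $o_j=u_j(x)o$. The elements $u_j(x)^{-1}u_{j+1}(x)$ lie in a finite set depending on $L$, and
\begin{equation}\label{eq:step}
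(o_{j+1}\cdot\phi_j(x))_{o_j}\gtrsim L,\qquad(o\cdot\phi_j(x))_{o_j}\leq c.
\end{equation}
In particular $d(o_j,o_{j+1})\gtrsim L$. For large $L$, hyperbolicity gives $(o\cdot o_{j+1})_{o_j}\lesssim0$. Consequently
\[ d(o,o_{j+1})\gtrsim d(o,o_j)+L,\qquad(o_j\cdot o_{j+1})_o\gtrsim d(o,o_j). \]
Take $L$ so large that $d(o,o_j)$ grows by at least $1$ at each step. Summing a geometric series shows that $o_j$ converges to a point $f'(x)\in\EL$, with
\begin{equation}\label{eq:tail}
d_\infty(o_j,f'(x))\leq Ce^{-\kappa d(o,o_j)},
\end{equation}
where $C$ does not depend on $L$. For fixed $j$ and $x'$ near $x$, we have $u_j(x)^{-1}u_j(x')\in\Theta$. So \eqref{eq:tail} shows that $f'$ is continuous.

It also shows that $(o\cdot f'(x))_{o_j}\leq c'$ for a constant $c'$ independent of $L$. For large $m$, therefore, $d(o_j,o_m)$ and $d(o,o_m)-d(o,o_j)$ differ by a bounded amount. Using this for $j$ and $j+1$ gives $(o_{j+1}\cdot f'(x))_{o_j}\gtrsim L$. With \eqref{eq:step} we get
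\[ (\phi_j(x)\cdot f'(x))_{o_j}\gtrsim L. \]
Let $\eta$ be given by Lemma~\ref{lem:criterion} for $K$ and $c'$. For large $L$, the last inequality puts $u_j(x)^{-1}f'(x)$ within $\eta$ of $K$. The lemma now gives $f'(x)\in\Cob_k$.

It remains to choose $u_0$. Given $t>0$, take a fine triangulation and points $Y(v)$ such that $d_\infty(\pi Y(v),f(x))<t\epsilon(x)$ whenever $x$ lies in a simplex with vertex $v$. Let $u_0$ be given by Lemma~\ref{lem:label}. Then $d_\infty(o_0,f(x))$, and hence also $e^{-\kappa d(o,o_0)}$, is at most a fixed multiple of $t\epsilon(x)$. By \eqref{eq:tail}, a small $t$ gives the theorem.
\end{proof}

\section{The N\"obeling property}\label{sec:nobeling}
A space $X$ has the \emph{locally finite $k$--discs property} if the following holds. Given an open cover $\mathcal U$ and maps $f_m:[0,1]^k\to X$, $m\geq1$, there are maps $f'_m$ whose images form a locally finite family, such that for all $m$ and $x$ the points $f_m(x)$ and $f'_m(x)$ lie in a common member of $\mathcal U$. We use the characterisation of \cite{Ageev,Levin,Nagorko}, in the form of \cite[Corollary~2.6]{HP}.

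\begin{thm}\label{thm:char}
A nonempty Polish space of dimension at most $k$ is homeomorphic to $\nu^k$ if it is $(k-1)$--connected, is locally $(k-1)$--connected, and has the locally finite $k$--discs property.
\end{thm}
In \cite{HP} the dimension is assumed to equal $k$. This is automatic, because the other hypotheses imply that the space contains a $k$--cube \cite[Theorem~2.5]{HP}.

\begin{prop}\label{prop:dim}
The space $\EL_k$ has dimension at most $k$.
\end{prop}
\begin{proof}
Let $E_r\subset\EL$ be the set of points of defect exactly $r$. For a track with $\dim P(\tau)=2n+1-r$, let $E_r(\tau)$ be the closed subset of $E_r$ carried by $\tau$. Sort the points $b\in E_r(\tau)$ by the open cell of $\cK_j$ containing $\Delta(b)$. By Lemma~\ref{lem:cells}(2) this partitions $E_r(\tau)$ into open sets. By Lemma~\ref{lem:cells}(1) these sets form a basis as $j$ varies. So $\dim E_r(\tau)\leq0$. Countably many such sets cover $E_r$ by Lemma~\ref{lem:defect}, and the sum theorem gives $\dim E_r\leq0$. A union of $k+1$ such subspaces has dimension at most $k$ \cite[Section~1.5]{Engelking}.
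\end{proof}

To verify the discs property we push discs towards skeleta, following the idea of \cite{HP,Gabai2}.

\begin{prop}\label{prop:discs}
Every $k$--residual set $X\subset\EL_k$ has the locally finite $k$--discs property. The cube may be replaced by any compact polyhedron $Q$ of dimension at most $k$.
\end{prop}
\begin{proof}
For $U\in\mathcal U$ choose an open set $\hat U\subset\PMF$ that contains $\Delta(b)$ for $b\in U$ and misses $\Delta(b)$ for $b\in X\setminus U$. Call a closed cell $e$ of some $\cK_j$ \emph{small} if $Z^2(e)\subset\hat U$ for some $U\in\mathcal U$. Let $L_j$ be the union of the closed cells of $\cK_j$ that are not small. These compact sets decrease. For $b\in X$, Lemma~\ref{lem:cells}(1) and semicontinuity show that $\Delta(b)$ misses $L_j$ for large $j$.

Put $\cK'_0=\cK_0$. Obtain $\cK'_{j+1}$ from $\cK'_j$ by subdividing only the subcomplex $L_j$, according to $\cK_{j+1}$. Each $\cK'_j$ is a finite cell complex whose closed cells are convex polytopes and are subcomplexes. Its open cells outside $L_j$ have small closure. Let $\Gamma_j$ be the union of $L_j$ and the $k$--skeleton of $\cK'_j$. The compact sets $\Gamma_j$ decrease. For $b\in X$, Lemma~\ref{lem:cells}(2) shows that $\Delta(b)$ meets only open cells of dimension at least $2n+1-k$, which is greater than $k$. Hence
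\begin{equation}\label{eq:miss}
\Delta(b)\cap Z^2(\Gamma_j)=\emptyset\quad\text{for all large }j.
\end{equation}

Now consider $f_m:Q\to X$. By compactness there is $j\geq m$ such that all the sets $\Delta(f_m(x))$ miss $L_j$. For $\lambda\in\PMF$ let $e(\lambda)$ be the closure of the open cell of $\cK'_j$ containing $\lambda$. Every pair $(x,\lambda)$ close enough to $G(f_m)$ has the following property:
\begin{equation}\label{eq:close}
f_m(x)\in U\text{ and }Z^2(e(\lambda))\subset\hat U\quad\text{for some }U\in\mathcal U.
\end{equation}
Indeed, let $(x_0,\lambda_0)\in G(f_m)$. For $\lambda$ near $\lambda_0$, the cell $e(\lambda)$ is one of finitely many small cells containing $\lambda_0$. A set $U$ witnessing that such a cell is small contains $f_m(x_0)$, and so contains $f_m(x)$ for $x$ near $x_0$.

By Lemma~\ref{lem:lift}, choose $h:Q\to\PMF$ whose graph consists of pairs satisfying \eqref{eq:close}. Cellular approximation gives a map $h'$ into the $k$--skeleton of $\cK'_j$ with $h'(x)\in e(h(x))$. In particular $h'(Q)\subset\Gamma_m$. Let $\cW$ be the open set of pairs $(x,\lambda)$ such that $\lambda$ is at distance less than $1/m$ from $Z^2(\Gamma_m)$, and some $U\in\mathcal U$ has $f_m(x)\in U$ and $\lambda\in\hat U$. It contains $Z^2(G(h'))$. Corollary~\ref{cor:project}, with $\Omega=\cG$, gives $f'_m:Q\to\EL$ with $G(f'_m)\subset\cW$. By Lemma~\ref{lem:baire} we may take its values in $X$. Then $f_m(x)$ and $f'_m(x)$ lie in a common member of $\mathcal U$.

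Finally let $b\in X$, and take $j$ as in \eqref{eq:miss}. For some $\epsilon>0$, all $b'$ near $b$ have $\Delta(b')$ at distance more than $\epsilon$ from $Z^2(\Gamma_j)$. No such $b'$ is a value of $f'_m$ when $m>\max(j,1/\epsilon)$. So the family is locally finite.
\end{proof}

\begin{thm}\label{thm:general}
Let $X$ be a $G_\delta$ subset of $\EL$ with $\Cob_k\subset X\subset\EL_k$, and let $E\subset\EL_k$ be $\sigma$--compact. Then $X\setminus E$ is homeomorphic to $\nu^k$.
\end{thm}
\begin{proof}
By Theorem~\ref{thm:approx}, every closed set disjoint from $\Cob_k$ is $k$--negligible. So $X$ is $k$--residual. Every compact set $C\subset\EL_k$ is also $k$--negligible. To see this, approximate a given map by a map $f$ into $\EL_k$. Apply Proposition~\ref{prop:discs} to the constant sequence $f$ and a cover of $\EL_k$ by small balls. All but finitely many of the resulting maps miss $C$.

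Thus $X\setminus E$ is $k$--residual. By Lemma~\ref{lem:baire} and Propositions~\ref{prop:dim} and~\ref{prop:discs}, it satisfies the hypotheses of Theorem~\ref{thm:char}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The set $\UE_k=\UE\cap\EL_k$ is a $G_\delta$ containing $\Cob_k$. So (1) is a case of Theorem~\ref{thm:general}.

For (2), take a map into $X\setminus E$ from a sphere of dimension less than $k$. By Corollary~\ref{cor:points} and Lemma~\ref{lem:baire}, it extends to a map $f$ of the ball into $\EL\setminus E$. The extension can be taken in a given neighbourhood of a point of $X\setminus E$ if the sphere is close enough to that point. Apply Theorem~\ref{thm:approx} to the open ball, with $\epsilon(x)$ small, less than the distance from $f(x)$ to $E$, and tending to zero at the boundary. The new map has the same boundary values and sends the interior into $\Cob_k\setminus E$. This proves both connectivity statements.

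Proposition~\ref{prop:dim} gives $\dim\Cob_k\leq k$. By (1), $\UE_k$ contains an embedded $k$--cube. Approximating the embedding gives maps from the cube to $\Cob_k$ whose point preimages have arbitrarily small diameter. Such maps cannot exist if the target has dimension less than $k$ \cite[Section~1.10]{Engelking}. Hence $\dim\Cob_k=k$.
\end{proof}

\end{document}
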